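\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\II}{\mathcal I}
\newcommand{\ZZ}{\mathcal Z}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{Int}

\begin{document}

\title[The Wulff construction in Pirogov--Sinai theory]{$\Gamma$-convergence and the Wulff construction in Pirogov--Sinai theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a large deviation principle of surface order for finite-range lattice systems in any dimension $d\ge2$, assuming only a Peierls condition with a large constant. No symmetry or correlation inequality is needed, any finite number of phases may coexist, and metastable ground states are allowed. The rate function is an anisotropic perimeter on partitions.

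This gives the Wulff construction on the whole low-temperature phase diagram of Pirogov--Sinai theory, and for the Potts model with many colors at its transition point.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

Phases in equilibrium are expected to be separated by interfaces that minimize a surface energy. For deterministic models this is a statement of $\Gamma$-convergence, proved in \cite{MM} for the gradient theory of phase transitions and in \cite{SV} for its nonlocal version. For a lattice system at positive temperature, the corresponding statement is a large deviation principle: a given arrangement of the phases in a box of side $N$ should have probability about $\exp(-N^{d-1}\FF)$, where $\FF$ is an anisotropic perimeter. Minimizing $\FF$ at fixed volume produces the Wulff crystal.

The general theory of low-temperature phase diagrams is due to Pirogov and Sinai \cite{PS,Za}. It constructs the pure phases of any finite-range model with a Peierls condition, but it does not say how they are arranged when they are forced to coexist. Extending the theory of Wulff shapes to this setting is one of the open problems in \cite[Part~2]{BIV}. Our aim is to carry out this extension. It matters because a typical first-order transition does not come from a symmetry, and a typical interaction is not ferromagnetic.

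We now describe the setting. Let $d\ge2$, let $S$ be a finite set of spins, and let $G\subset S$ be a nonempty subset, the \emph{ground states}, ordered in an arbitrary way. For a site $x$ put $x^+=x+\{-1,0,1\}^d$. The energy $\Phi_x(\sigma)\in\R$ of a configuration $\sigma$ at $x$ is a translation invariant function of the spins in $x^+$; it includes the inverse temperature. On the torus $\T_N=(\Z/N\Z)^d$ we consider
$$\mu_N(\sigma)\ \propto\ e^{-H_N(\sigma)},\qquad H_N(\sigma)=\sum_{x\in\T_N}\Phi_x(\sigma).$$
A site $x$ is \emph{$q$-correct}, for $q\in G$, if $\sigma\equiv q$ on $x^+$. We then call $q$ its \emph{label} and write $\Phi_x(\sigma)=e_q$. We set $e_{\min}=\min_q e_q$, and we let $B(\sigma)$ be the set of sites that are not correct for any $q$.

\begin{defn}\label{P}
The \emph{Peierls condition} holds with constant $\kappa$ if there is $C$ such that, for all large $N$ and all $B\subset\T_N$,
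$$\sum_{\sigma:\,B(\sigma)=B}\exp\Big(-\sum_{x\in B}(\Phi_x(\sigma)-e_{\min})\Big)\le Ce^{-\kappa|B|}.$$
\end{defn}

This includes the setting of \cite{PS}. There one takes $\beta(H_0+\lambda H_1)$, where $H_0$ and $H_1$ are periodic and of finite range, and $H_0$ has finitely many periodic ground states and satisfies the usual Peierls bound. Grouping sites into blocks makes the ground states constant and the range equal to one. For small $\lambda$, every finite perturbation of a ground state then satisfies $\sum_{x\in B}(\Phi_x-e_{\min})\ge c\beta|B|$. Truncating a periodic configuration outside larger and larger cubes gives the same bound on $\T_N$. A nonempty $B$ and the spins on it determine $\sigma$, so Definition~\ref{P} holds with $\kappa=c\beta-\log|S|$.

The definition also covers transitions driven by entropy. In Section~\ref{S5} we check it for the Potts model with many colors.

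When $\kappa$ is large, the theory selects a nonempty set $G_*\subset G$ of \emph{stable} ground states, recalled in Section~\ref{S2}. Each $q\in G_*$ gives rise to a pure phase. We denote by $\rho_q\in\R^S$ the law of one spin in that phase.

Let $\T=(\R/\Z)^d$, and let $X$ be the set of measurable maps $u:\T\to[0,1]^S$, with the weak-$*$ topology. The \emph{profile} of $\sigma$ is the element $u_N\in X$ whose value at $y$ is the unit mass at $\sigma_{\lfloor Ny\rfloor}$.

By a \emph{partition} we mean a partition $E=(E_q)_{q\in G_*}$ of $\T$ into sets of finite perimeter, and we put $J_E=\bigcup_q\partial^*E_q$. The limit functional is
$$\FF(E)=\sum_{p<q}\int_{\partial^*E_p\cap\partial^*E_q}\tau_{pq}(\nu)\,d\HH^{d-1},$$
where the normal $\nu$ points into $E_p$. The surface tensions $\tau_{pq}$ are defined in \eqref{tau} below and extended by $1$-homogeneity. For $u\in X$ we set
$$\II(u)=\begin{cases}\FF(E)&\text{if $u=\sum_q\rho_q\chi_{E_q}$ for a partition $E$,}\\ +\infty&\text{otherwise.}\end{cases}$$

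Our results are as follows.

\begin{thm}\label{T1}
There is $\kappa_0$, depending only on $d$, such that the Peierls condition with $\kappa\ge\kappa_0$ has the following consequences. The limits $\tau_{pq}$ exist in every direction and are convex, $\FF(E)\ge c\,\HH^{d-1}(J_E)$ for some $c>0$, and $\II$ is lower semicontinuous. Moreover,
\begin{itemize}
\item[(i)] for every closed $K\subset X$,
$$\limsup_{N\to\infty}N^{1-d}\log\mu_N(u_N\in K)\le-\inf_K\II;$$
\item[(ii)] for every open $\mathcal O\subset X$,
$$\liminf_{N\to\infty}N^{1-d}\log\mu_N(u_N\in\mathcal O)\ge-\inf_{\mathcal O}\II.$$
\end{itemize}
\end{thm}

\begin{thm}\label{T2}
Under the same assumption, fix volumes $v_q\ge0$, $q\in G_*$, with sum $1$. Let $m$ be the minimum of $\FF$ among the partitions with these volumes, and let $\mathcal M\subset X$ be the set of profiles of the minimizers. Let $\mathcal A_\delta$ be the event $|\int_\T u_N-\sum_qv_q\rho_q|\le\delta$.
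\begin{itemize}
\item[(i)] The upper and lower limits of $N^{1-d}\log\mu_N(\mathcal A_\delta)$ both tend to $-m$ as $\delta\to0$. For every neighborhood $\mathcal O$ of $\mathcal M$ and all small $\delta>0$,
$$\mu_N(u_N\in\mathcal O\mid\mathcal A_\delta)\to1.$$
\item[(ii)] If $p<q$, $v_p+v_q=1$ and $v_q>0$ is small, then the minimizers are the partitions in which $E_q$ is a translate of the Wulff shape
$$W=\{y:\ y\cdot\nu\le\tau_{pq}(\nu)\text{ for all }\nu\},$$
dilated to have volume $v_q$.
\end{itemize}
\end{thm}

An individual $\tau_{pq}$ need not be positive, since adding a discrete divergence to $\Phi$ can change it by a linear function without changing $\FF$. Ground states that are not stable may wet the interfaces, and this effect is contained in $\tau_{pq}$. We do not treat walls or infinite values of $\Phi$.

The Wulff construction was established for the planar Ising model in \cite{DKS}, and up to the critical point in \cite{IS}. In higher dimension it was obtained for percolation in \cite{Ce}, for the Ising model in \cite{Bo,CP1}, and for the ordered phases of the Potts model in \cite{CP2}, within the $L^1$ approach that began with \cite{ABCP}. The coarse graining behind these proofs has been extended to the whole coexistence region of the Ising model \cite{Bo2,Se}, and recently of real-valued spin models \cite{GKPPS}. These higher-dimensional results rely on monotonicity or on a random cluster representation.

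Without such tools, rigid interfaces in a coordinate direction were studied in \cite{HKZ}. The closest earlier work is that of Bodineau and Presutti \cite{BP}. They proved the existence of a surface tension and the Wulff construction, in every dimension, for one particular two-phase model of the Pirogov--Sinai class without spin flip symmetry. As far as we know, Theorems~\ref{T1} and~\ref{T2} are the first results of this kind for the general class. The same applies to the coexistence of order and disorder in the Potts model with $d\ge3$.

The proof follows the scheme of Savin and Valdinoci \cite[Section~4]{SV}. They glue two competitors for a nonlocal energy across a shell on which little energy is stored, and they use this to compare a function, near each point of the reduced boundary, with the optimal flat transition. Here the nonlocal energy appears when the small contours are summed out, as in \cite{DKS}. The pure phases then become exact zeros of the energy, and one can glue without creating a wall of surface-order cost. What has to be added is the control of the entropy of the gluing and of the metastable regions, for which no convergent expansion is available. The selection of a shell goes back to De Giorgi \cite{DG}. Its probabilistic relatives are the minimal section argument of \cite{Bo} and the separation estimates of \cite{Ce,CP1}.

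Section~\ref{S2} constructs the effective energy, and Section~\ref{S3} proves compactness. Section~\ref{S4} contains the gluing estimate and the proofs of both theorems. Section~\ref{S5} deals with the Potts model.

We close with some notation. Distances and diameters on the lattice are taken in the $\ell^\infty$ norm. Sites at distance one are adjacent, and connectedness refers to this relation. We write $\partial V$ for the set of sites outside $V$ that are adjacent to $V$, and $V^+=V\cup\partial V$. From now on $\kappa$ is large in terms of $d$. Constants $C,c$ may depend on the model.

\section{The effective energy of the large contours}\label{S2}

Let $\Omega_q(\sigma)$ be the set of $q$-correct sites. Every neighbor of such a site has spin $q$. Hence the sets $\Omega_q$ are mutually non-adjacent, and their boundaries are disjoint subsets of $B(\sigma)$.

A \emph{contour} is a connected component of $B(\sigma)$. For a finite connected $\gamma\subset\Z^d$, let $\Int\gamma$ be the union of the bounded components of $\Z^d\setminus\gamma$, and let $V(\gamma)=\gamma\cup\Int\gamma$. We call $V(\gamma)^+$ the \emph{hull} of $\gamma$. Counting along parallel lines gives
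\begin{equation}\label{vol}
|V(\gamma)|\le(\diam\gamma+1)|\gamma|\le|\gamma|^2 .
\end{equation}
If $\gamma$ is a contour, then in each component of its complement the sites adjacent to $\gamma$ are correct and share one label \cite[Chapter~7]{FV}. Thus we can \emph{erase} $\gamma$ by giving all the sites of $V(\gamma)$ the exterior label. This removes $\gamma$ and the contours inside it, and leaves the others unchanged.

Applying Definition~\ref{P} to many distant copies of $\gamma$ and taking a root, we get
\begin{equation}\label{P1}
\sum_\sigma\exp\Big(-\sum_{x\in\gamma}(\Phi_x(\sigma)-e_{\min})\Big)\le e^{-\kappa|\gamma|},
\end{equation}
where $\sigma$ runs over the configurations with $B(\sigma)=\gamma$ and a given exterior label $q$.

For finite $V$ and $1\le k\le\infty$, let $Z^k_q(V)$ be the sum of $\exp(-\sum_{x\in V}\Phi_x)$ over the configurations that equal $q$ near infinity and whose contours have diameter at most $k$ and hull in $V$. We write $Z_q=Z_q^\infty$. With $\sigma$ as in \eqref{P1}, let $\Int_m$ be the part of $\Int\gamma$ where $\sigma=m$, and put
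$$K_q(\gamma)=\sum_\sigma\exp\Big(-\sum_{x\in\gamma}(\Phi_x(\sigma)-e_q)\Big)\prod_{m\in G}\frac{Z_m(\Int_m)}{Z_q(\Int_m)}.$$
For weights $w\ge0$, let $\Xi_w(V)$ be the sum of $\prod w(\gamma)$ over the families of mutually non-adjacent, disjoint, connected sets with hulls in $V$. Summing over the interiors gives the standard identity
\begin{equation}\label{poly}
Z^k_q(V)=e^{-e_q|V|}\,\Xi_w(V),\qquad w(\gamma)=K_q(\gamma)\,1_{\diam\gamma\le k}.
\end{equation}

We use the cluster expansion \cite{KP}, \cite[Chapter~5]{FV} in the following form. There are $\theta=\theta(d)$ and a translation invariant function $\bar\psi\ge0$ on finite connected sets such that, whenever $0\le w(\gamma)\le e^{-\theta|\gamma|}$,
\begin{equation}\label{CE}
\log\Xi_w(V)=\sum_{A\subset V}\psi_w(A),\qquad|\psi_w|\le\bar\psi,\qquad\sum_{A\ni0}\bar\psi(A)e^{\diam A}\le\frac12 .
\end{equation}
Here $\psi_w(A)$ is the total weight of the clusters whose hulls have union $A$. The last sum stays finite if each cluster is counted in absolute value and multiplied by a fixed power of its size.

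If $w$ is translation invariant and $s_w=\sum_{A\ni0}\psi_w(A)/|A|$, it follows that $0\le s_w\le1/2$ and
\begin{equation}\label{CE2}
\big|\log\Xi_w(V)-s_w|V|\big|\le|\partial V|/2 .
\end{equation}
Also, $s_w\le\sum_{\gamma\ni0}w(\gamma)\le e^{-n}$ if $w$ vanishes on the sets with fewer than $n$ sites.

Call $\gamma$ \emph{good} for $q$ if $K_q(\gamma)\le e^{-\kappa|\gamma|/2}$. Let $s_q$ and $\psi_q$ correspond to the weight $K_q$ restricted to the good sets, and put
$$h_q=e_q-s_q,\qquad f=\min_qh_q\le e_{\min},\qquad a_q=h_q-f.$$
The stable ground states are those with $a_q=0$. The next lemma is Zahradn\'ik's argument \cite{Za}, with an extra volume term that we need.

\begin{lemma}\label{Z}
If $q$ is stable, every $\gamma$ is good for $q$. For all $q\in G$, all $k$ and all finite $V$,
$$Z^k_q(V)\le\exp\big(-(f+b)|V|+|\partial V|\big),\qquad b=\min\{a_q/2,\ 1/(k+1)\}.$$
\end{lemma}

\begin{proof}
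We argue by induction on $|V|$. By \eqref{CE2} we have $Z_q(V')\ge\exp(-h_q|V'|-|\partial V'|/2)$ for every $V'$. Also, $e_q-e_{\min}\le a_q+1/2$. Together with \eqref{P1} and the induction hypothesis, these give
$$K_q(\gamma)\le\exp\big(-(\kappa-2)|\gamma|+a_q|V(\gamma)|\big)$$
whenever the hull of $\gamma$ lies in $V$. Call $\gamma$ \emph{big} if $a_q(\diam\gamma+1)>\kappa/4$. By \eqref{vol}, the other sets are good. If $a_q=0$ there are no big sets, and both claims follow from \eqref{CE2}.

Let $a_q>0$. Fix the big external contours $\gamma_i$, and put $V_0=V\setminus\bigcup V(\gamma_i)$. We bound the sum over $V_0$ by \eqref{CE2}, and the sums over the interiors by induction. This gives
$$Z_q^k(V)\le e^{-f|V|+|\partial V|/2}\sum_{\{\gamma_i\}}e^{-a_q|V_0|}\prod_ie^{-(\kappa-3/2)|\gamma_i|}.$$
By \eqref{vol}, $b|V|\le a_q|V_0|/2+\sum|\gamma_i|$. Let $w(\gamma)=e^{-\kappa|\gamma|/2}$ on the big sets of diameter at most $k$, and $w=0$ otherwise. Then $s_w\le e^{-\kappa/(4a_q)}\le a_q/2$. Hence, by \eqref{CE2},
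$$e^{-a_q|V_0|/2}\le e^{-s_w|V|}\prod_ie^{s_w|V(\gamma_i)|}\le e^{-s_w|V|}\prod_ie^{|\gamma_i|}\,\Xi_w(\Int\gamma_i).$$
Therefore the sum over $\{\gamma_i\}$ is at most $e^{-b|V|-s_w|V|}\,\Xi_w(V)\le e^{-b|V|+|\partial V|/2}$.
\end{proof}

For stable $q$, the measures associated with $Z_q(V)$ converge, by \eqref{CE}, as $V$ exhausts $\Z^d$. The limit is the pure phase $q$. The bound on $K_q$ gives $\rho_q(q)\ge3/4$, so the vectors $\rho_q$ are linearly independent.

From now on $k=\lceil\log^2N\rceil$, unless we write $k=\infty$. A contour is \emph{small} if its diameter is at most $k$, and \emph{large} otherwise. Small contours in $\T_N$ lift to $\Z^d$, and the clusters of diameter larger than $k$ have total weight $O(N^de^{-k})=o(1)$. So \eqref{CE}, \eqref{CE2} and Lemma~\ref{Z} remain valid for small contours in $V\subset\T_N$, with an error $o(1)$ in the logarithms.

Put $Y_q^k(V)=e^{f|V|}Z_q^k(V)$. This quantity is multiplicative over disjoint non-adjacent sets. It also satisfies
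\begin{equation}\label{Lip}
|\log Y_q^k(V)-\log Y_q^k(V')|\le Ck^d\,|V\triangle V'| .
\end{equation}
Indeed, if $V\subset V'$, erase the contours whose hull meets $V'\setminus V$. This changes spins only in a fixed set of at most $Ck^d|V'\setminus V|$ sites, and $\Phi$ is bounded.

We can now define the energy. For a configuration $\xi$ on $\Z^d$, write $B=B(\xi)$ and $\Omega_q=\Omega_q(\xi)$. Let $U=\bigcup_{q\notin G_*}\Omega_q$ be the metastable region. Set $\Psi_y(\xi)=0$ for $y\notin B$, and
$$\Psi_y(\xi)=\Phi_y(\xi)-f+\sum_{A\ni y}\frac1{|A\cap B|}\sum_{q\in G_*}\psi_q(A)\frac{|A\cap\Omega_q|}{|A|}\qquad\text{for }y\in B .$$
Configurations on $\T_N$ are extended periodically. By \eqref{CE}, $\Psi_y$ is bounded, $\Psi_y\ge\Phi_y-e_{\min}-1/2$ on $B$, and
\begin{equation}\label{loc}
|\Psi_y(\xi)-\Psi_y(\xi')|\le Ce^{-t}\quad\text{if $\xi=\xi'$ within distance $t$ of $y$.}
\end{equation}
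The \emph{effective energy} of $\xi$ in $V$ is
$$\EE_k(\xi,V)=\sum_{y\in V}\Psi_y(\xi)-\sum_{q\notin G_*}\log Y^k_q(\Omega_q\cap V).$$

The \emph{skeleton} of $\sigma$ is obtained by erasing all its small contours. The configurations with skeleton $\xi$ are those obtained from $\xi$ by inserting small contours with hulls in the sets $\Omega_q(\xi)$. Their total weight is $\exp(-\sum_{x\in B}\Phi_x(\xi))\prod_qZ_q^k(\Omega_q)$.

For stable $q$ we have $f=e_q-s_q$, and so
\begin{equation}\label{id}
e_q|V|-\sum_{A\subset V}\psi_q(A)=f|V|+\sum_{A\not\subset V}\psi_q(A)\frac{|A\cap V|}{|A|}.
\end{equation}
A connected set that meets $\Omega_q$ fails to be contained in it exactly when it meets $B$. Taking $V=\Omega_q$ in \eqref{id}, we conclude that, uniformly in the skeleton $\xi$,
\begin{equation}\label{weight}
\sum_{\sigma\text{ with skeleton }\xi}e^{-H_N(\sigma)}=\exp\big(-fN^d-\EE_k(\xi,\T_N)+o(1)\big).
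\end{equation}

\section{Compactness}\label{S3}

Define
$$g_x(\sigma)=(\Phi_x(\sigma)-e_{\min}-3)\,1_{x\in B(\sigma)}.$$
Let $\mathcal Y\subset\T_N$ and $j\ge0$. Consider the configurations that have at most $j$ small contours, each of which meets $\mathcal Y$. The sum over these configurations satisfies
\begin{equation}\label{count}
\sum_\sigma\exp\Big(-\sum_{x\in\T_N}g_x(\sigma)\Big)\le C\sum_{i\le j}\binom{|\mathcal Y|}{i}.
\end{equation}
To see this, apply Definition~\ref{P} and then sum over the components of $B$. The sum of $e^{-(\kappa-3)|\gamma|}$ over the connected sets containing a given site is at most $1$, and the large ones contribute at most $e^{-k}$ to it. Finally, $(1+e^{-k})^{N^d}\le2$.

On the other hand, Lemma~\ref{Z} gives, for large $N$,
\begin{equation}\label{coer}
\EE_k(\xi,V)\ge\sum_{x\in V}g_x(\xi)+|B\cap V|+\frac{|U\cap V|}{k+1}-C|U\cap\partial(V^c)|-o(1).
\end{equation}
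The same bound holds for $k=\infty$ on $\Z^d$.

Let $\chi^N=(\chi^N_q)_{q\in G_*}$, where $\chi_q^N(y)=1$ if $\lfloor Ny\rfloor$ is $q$-correct for the skeleton, and $\chi_q^N(y)=0$ otherwise. Below, $B$ and $U$ refer to the skeleton, and $\chi_E=(\chi_{E_q})_{q\in G_*}$.

\begin{prop}\label{comp}
Each skeleton $\xi$ has probability $\exp(-\EE_k(\xi,\T_N)+O(1))$. For every $M$,
\begin{equation}\label{tight}
\mu_N\Big(|B|+\frac{|U|}{k+1}>MN^{d-1}\Big)\le Ce^{-MN^{d-1}} .
\end{equation}
Any sequence of skeletons outside these events has a subsequence along which $\chi^N\to\chi_E$ in $L^1$, for a partition $E$ with $\HH^{d-1}(J_E)\le CM$.
\end{prop}

\begin{proof}
By \eqref{coer} with $V=\T_N$ and \eqref{count} with $j=0$,
$$\sum_\xi\exp\Big(-\EE_k(\xi,\T_N)+|B|+\frac{|U|}{k+1}\Big)\le C.$$
A constant skeleton with a stable label has energy zero. So \eqref{weight} gives the first two claims. Outside the event in \eqref{tight}, the total variation of $\chi^N$ is at most $C|B|N^{1-d}\le CM$, and $|B\cup U|=o(N^d)$. The last claim follows from compactness in $BV$.
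\end{proof}

The profile is determined by the skeleton, up to an error that is invisible at surface order.

\begin{lemma}\label{LLN}
For every $\varphi\in C(\T)$, $s\in S$ and $\delta>0$,
$$\lim_{N\to\infty}N^{1-d}\log\mu_N\Big(\Big|\int_\T\varphi\,\Big(u_N(s)-\sum_{q\in G_*}\rho_q(s)\chi_q^N\Big)\Big|>\delta\Big)=-\infty .$$
\end{lemma}

\begin{proof}
By \eqref{tight} we may condition on a skeleton with $|B\cup U|\le CkN^{d-1}$. Assume $|\varphi|\le1$ and fix a stable $q$. The spins in $\Omega_q$ are distributed according to $Z_q^k(\Omega_q)$. Let
$$F=\sum_{x\in\Omega_q}\varphi(x/N)\,1_{\sigma_x=s},$$
and add $-tF$ to the energy, with $|t|\le1/k$.

Formula \eqref{poly} persists with position-dependent weights. By \eqref{vol}, the weight of a small $\gamma$ changes by a factor at most $e^{2|t||V(\gamma)|}\le e^{4|\gamma|}$. Its first two derivatives in $t$ are bounded by the weight times $C|\gamma|^4$. Hence the cluster expansion still converges, and the second derivative in $t$ of the logarithm of the partition function is at most $CN^d$.

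Chebyshev's inequality with $t=\pm1/k$ shows that $F$ deviates from its conditional mean by $\delta N^d$ with probability at most $2\exp(-\delta N^d/k+CN^d/k^2)$. Differentiating the expansion with respect to a field at a single site $x$ shows that the conditional probability of $\sigma_x=s$ is $\rho_q(s)+O(e^{-\dist(x,B)}+e^{-k})$. The errors add up to $o(N^d)$, and the claim follows.
\end{proof}

\section{$\Gamma$-convergence of the free energy}\label{S4}

For ferromagnets, correlation inequalities provide both the existence of the surface tension and the decoupling of distant pieces of an interface. Here we obtain both by cutting and gluing skeletons.

Fix stable labels $p<q$ and a unit vector $\nu$. Let $j$ be the first index with $|\nu_j|=|\nu|_\infty$, and put
$$Q^\nu=\{y\in\R^d:\ |y_j|<d,\ |y_i|<1/2\text{ for }i\ne j\},\qquad Q_L=LQ^\nu\cap\Z^d .$$
The hyperplane $\nu^\perp$ crosses only the lateral faces of $Q^\nu$, and its section has area $1/|\nu|_\infty$. The \emph{flat configuration} is $\zeta_x=p$ for $x\cdot\nu\ge0$, and $\zeta_x=q$ otherwise.

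An \emph{interface in $Q_L$} is a configuration that equals $\zeta$ outside $Q_L$ and has exactly one contour. We define
\begin{equation}\label{tau}
\ZZ_L=\sum_{\xi\text{ interface in }Q_L}e^{-\EE_\infty(\xi,Q_L^+)},\qquad
\tau_{pq}(\nu)=-\lim_{L\to\infty}\frac{|\nu|_\infty\log\ZZ_L}{L^{d-1}} .
\end{equation}
The existence of the limit is proved in Proposition~\ref{paste}.

We have $|\log\ZZ_L|\le CL^{d-1}$. The lower bound comes from $\xi=\zeta$. For the upper bound, replace $\xi$ by $p$ outside $Q_L$. This changes $\sum_{Q_L^+}g_x$ by at most $CL^{d-1}$, and every contour of the new configuration passes near $\partial Q_L$. Then use \eqref{coer}, and \eqref{count} in a torus of side $10dL$.

The next proposition plays the role of \cite[Proposition~4.1]{SV}. Fix $0<r<1/(10d)$. Let $rN/2\le L\le rN$, and regard a translate $Q$ of $Q_L$ as a subset of $\T_N$, with $\zeta$ translated accordingly. Let $\Sigma$ be the shell of sites within distance $3k$ of $\partial Q$. A skeleton $\xi$ is \emph{$\delta$-admissible} for $Q$ if
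\begin{equation}\label{adm}
|(B\cup U)\cap\Sigma|\le N^{d-3/2},\qquad
|\{x:\ \dist(x,\partial Q)\le3,\ \xi_x\ne\zeta_x\}|\le\delta L^{d-1}.
\end{equation}

\begin{prop}\label{glue}
Let $\omega$ run over the restrictions to $Q$ of the $\delta$-admissible skeletons. Then, uniformly in $L$,
$$\sum_\omega\ \max_{\xi}\ e^{-\EE_k(\xi,Q)}\le\ZZ_L\exp\big(C\delta L^{d-1}+o(N^{d-1})\big),$$
where the maximum is over the $\delta$-admissible skeletons with $\xi|_Q=\omega$.
\end{prop}

\begin{proof}
Let $\tilde\xi$ be the configuration on $\Z^d$ equal to $\omega$ in $Q$ and to $\zeta$ outside. Let $\hat\xi$ be obtained from $\tilde\xi$ by erasing the small contours.

A finite contour $\gamma$ of $\tilde\xi$ lies in the box $Q^+$, and so does $V(\gamma)$. A site of $V(\gamma)\cap\partial Q$ has a neighbor outside $Q^+$, so it already carries the exterior label of $\gamma$. Thus erasing finite contours changes nothing outside $Q$.

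\medskip
\emph{The entropy of the gluing.} Let $\gamma$ be a small contour of $\tilde\xi$. Since $\xi$ has no small contours, $\gamma$ contains a site $y$ within distance $3$ of $\partial Q$. We claim that $B(\xi)\cup B(\zeta)$ has a site within distance $k+6$ of $y$.

Otherwise $\xi$ and $\zeta$ are both constant in the ball of radius $k+6$ around $y$. If the two constants agree, then $y$ is correct for $\tilde\xi$. If they differ, then all the sites of $\partial Q$ near $y$ are incorrect, and $\gamma$ has diameter larger than $k$. Both conclusions are false, and the claim follows.

By \eqref{adm}, the erased sets $V(\gamma)$ therefore contain at most
$$n_0=Ck^d(N^{d-3/2}+kN^{d-2})$$
sites, all within distance $k+3$ of $\partial Q$. Both $n_0\log N$ and $k^dn_0$ are $o(N^{d-1})$. In particular, each $\hat\xi$ comes from at most $\exp(o(N^{d-1}))$ restrictions $\omega$.

\medskip
\emph{The energy of the gluing.} If $y\in Q\setminus\Sigma$, then $\hat\xi=\xi$ within distance $k$ of $y$. By \eqref{loc}, the corresponding terms $\Psi_y$ differ by $o(1)$ in total.

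In $\Sigma\cap Q^+$ the terms are bounded, and they vanish outside $B(\xi)\cup B(\tilde\xi)$. A site of $Q^+$ that is incorrect for $\tilde\xi$ and correct for $\xi$ has in its neighborhood a site outside $Q$ where $\xi\ne\zeta$. By \eqref{adm}, there are at most $C\delta L^{d-1}$ such sites.

Finally, let $m\notin G_*$. The sets $\Omega_m(\hat\xi)$ and $\Omega_m(\xi)\cap Q$ differ only in $U(\xi)\cap\Sigma$ and in the erased sets. So \eqref{Lip} gives
\begin{equation}\label{g2}
\EE_k(\hat\xi,Q^+)\le\EE_k(\xi,Q)+C\delta L^{d-1}+o(N^{d-1}).
\end{equation}

\medskip
\emph{Reduction to one contour.} It remains to bound the sum of $\exp(-\EE_k(\hat\xi,Q^+))$ over all the configurations without small contours that equal $\zeta$ outside $Q$.

Erasing all the finite contours of $\hat\xi$ gives an interface $\xi_0$ in $Q$. Indeed, for $d\ge3$ the set $B(\zeta)\setminus Q^+$ is connected. For $d=2$ its two halves belong to the same contour, since no path of correct sites can join the label $p$ to the label $q$.

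Let $\Lambda$ be the box concentric with $Q$ and three times as large. For $\sigma$ equal to $\zeta$ outside $Q$, and $l\in\{k,\infty\}$, put
$$\mathcal W^l(\sigma)=\exp\Big(-\sum_{x\in B(\sigma)\cap\Lambda}\Phi_x(\sigma)\Big)\prod_{m\in G}Z_m^l(\Omega_m(\sigma)\cap\Lambda).$$
This is the total weight of the configurations obtained from $\sigma$ by inserting contours of diameter at most $l$ with hulls in the sets $\Omega_m(\sigma)\cap\Lambda$. The families counted by $\mathcal W^k(\hat\xi)$ are disjoint for different $\hat\xi$. Each is contained in the family counted by $\mathcal W^\infty(\xi_0)$. Hence
\begin{equation}\label{g3}
\sum_{\hat\xi}\mathcal W^k(\hat\xi)\le\sum_{\xi_0}\mathcal W^\infty(\xi_0).
\end{equation}

Expand the stable factors of $\mathcal W^l(\sigma)$ by \eqref{CE} and \eqref{id}. The sets $A$ that miss $Q^+$ give a contribution independent of $\sigma$. Those that meet both $Q^+$ and $\Lambda^c$ give $o(1)$, and so does the restriction on the diameter when $l=k$. Distribute each remaining term equally among the sites of $A\cap B(\sigma)$, as in the definition of $\Psi$. The sites outside $Q^+$ belong to $B(\zeta)$, and together they receive at most
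$$C\sum_{y\in B(\zeta)\setminus Q^+}e^{-\dist(y,Q^+)}\le CL^{d-2}.$$
Therefore
$$-\log\mathcal W^l(\sigma)=\EE_l(\sigma,Q^+)+c_\Lambda+O(L^{d-2}),$$
with $c_\Lambda$ independent of $\sigma$ and $l$. By \eqref{g3}, the sum we had to bound is at most $\ZZ_Le^{CL^{d-2}}$. Together with \eqref{g2} and the entropy bound, this proves the proposition.
\end{proof}

In the opposite direction, interfaces can be placed side by side.

\begin{prop}\label{paste}
The limit in \eqref{tau} exists. Moreover, for each $\eta>0$ there is $L$ with the following property. For all large $M$, the interfaces in $Q_M$ for which every component of $U$ has diameter at most $2dL$ contribute at least
$$\exp\big(-(\tau_{pq}(\nu)+\eta)M^{d-1}/|\nu|_\infty\big)$$
to $\ZZ_M$.
\end{prop}

\begin{proof}
Let $\tau$ be the lower limit of $-|\nu|_\infty L^{1-d}\log\ZZ_L$, and take a large $L$ at which this quantity is at most $\tau+\eta/2$. Choose an odd integer $L'$ between $L+2\sqrt L$ and $L+2\sqrt L+2$. Divide $\Z^d$ into columns parallel to the $j$-th axis, with cubic bases of side $L'$.

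Consider the $n$ columns whose bases lie in the base of $Q_M$. On the axis of each of them choose a site $z$ within distance $1$ of $\nu^\perp$. Fill the column with the translate by $z$ of an arbitrary interface in $Q_L$. Use $\zeta$ in all the other columns.

Outside the boxes $z+Q_L$, the result has spin $p$ on one side of a graph and spin $q$ on the other. Its incorrect sites along this graph are connected across the faces of the columns. Each inserted contour is attached to them, and for $d=2$ it joins the two sides of its box. So the result is an interface in $Q_M$, and different choices give different interfaces.

The metastable region lies in the boxes $z+Q_L$, so its weight factorizes. By \eqref{loc}, for $y\in z+Q_L^+$ the term $\Psi_y$ differs by at most $Ce^{-\sqrt L}$ from its value in the inserted interface. The number of other incorrect sites in $Q_M^+$ is at most $CnL^{d-3/2}+CLM^{d-2}$. The total contribution of our interfaces is thus at least
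$$\ZZ_L^{\,n}\exp\big(-CnL^{d-3/2}-CLM^{d-2}\big).$$
We have $nL^{d-1}=M^{d-1}(1+O(L^{-1/2})+o(1))$ as $M\to\infty$, and $|\tau|\le C$. This gives the stated bound with $\tau$ in place of $\tau_{pq}(\nu)$. Since $\eta$ is arbitrary, the upper limit is at most $\tau$.
\end{proof}

The functions $\tau_{pq}$ are bounded on the unit sphere. They are Borel, since each $\ZZ_L$ is a Borel function of $\nu$.

\subsection{Blow-up at the reduced boundary}\label{blow}

Fix a partition $E$ and a small $\eta>0$. From here on, constants may depend on $E$, but not on $\eta$ or $N$.

At $\HH^{d-1}$-almost every point of $J_E$, the blow-up of $E$ consists of two half-spaces, and the point is a Lebesgue point of the integrand of $\FF$ on $J_E$ \cite[Chapters~3 and~4]{AFP}. The Vitali--Besicovitch covering theorem then gives finitely many boxes $R_i=y_i+r_iQ^{\nu_i}$, with disjoint closures and $r_i\le\eta$, and labels $p_i<q_i$, with the following properties.
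\begin{itemize}
\item[(a)] With $\tau_i=\tau_{p_iq_i}(\nu_i)$, we have $\sum r_i^{d-1}\le C$ and
$$\Big|\sum_i\tau_i\,r_i^{d-1}/|\nu_i|_\infty-\FF(E)\Big|\le C\eta .$$
\item[(b)] In $R_i$, the partition $E$ differs from the flat partition with data $p_i,q_i,\nu_i$ on a set of measure at most $\eta^2r_i^d$.
\item[(c)] The part of $J_E$ outside the boxes $y_i+(1-\eta)r_iQ^{\nu_i}$ has area at most $C\eta$.
\end{itemize}
Let $\zeta^i$ be the corresponding flat configuration centered at $\lfloor Ny_i\rfloor$.

We discretize $E$ by letting $\bar\xi_x$ be a label that occupies the largest volume in the cube $(x+[0,1)^d)/N$. This converges to $E$ in measure. If $x\in B(\bar\xi)$, the relative isoperimetric inequality shows that $J_E$ has area at least $cN^{1-d}$ in the union of the cubes indexed by $x^+$. Hence $|B(\bar\xi)|\le CN^{d-1}$.

Next we select the shells. Consider the boxes $Q_i=\lfloor Ny_i\rfloor+Q_{L_i}$, built with the direction $\nu_i$, where $L_i$ is an integer and
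$$(1-2\eta/3)r_iN\le L_i\le(1-\eta/3)r_iN .$$
Let $O=\T_N\setminus\bigcup Q_i$. By (c), for every choice of the $L_i$ and for large $N$,
\begin{equation}\label{left}
|B(\bar\xi)\cap O^+|\le C\eta N^{d-1}.
\end{equation}

Let $\xi$ be a skeleton outside the event in \eqref{tight}, and assume that $\|\chi^N-\chi_E\|_{L^1}\le\eta^2\min_ir_i^d$. By (b), both $\xi$ and $\bar\xi$ differ from $\zeta^i$ on at most $C\eta^2(r_iN)^d$ sites of $NR_i$. Also, $|B\cup U|\le M(k+1)N^{d-1}$. A given site is within distance $t\ge1$ of $\partial Q_i$ for at most $Ct$ of the roughly $\eta r_iN/3$ values of $L_i$. Averaging over $L_i$ therefore gives a value for which
\begin{equation}\label{shell}
\begin{gathered}
\text{$\xi$ is $C\eta$-admissible for $Q_i$, and}\\
|\{x:\ \dist(x,\partial Q_i)\le3,\ \bar\xi_x\ne\zeta^i_x\}|\le C\eta L_i^{d-1}.
\end{gathered}
\end{equation}

\subsection{Bounding the free energy from below}

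\begin{prop}\label{low}
For every partition $E$,
$$\lim_{\delta\to0}\ \limsup_{N\to\infty}\ N^{1-d}\log\mu_N\big(\|\chi^N-\chi_E\|_{L^1}<\delta\big)\le-\FF(E).$$
\end{prop}

\begin{proof}
Take $M>|\FF(E)|$ in \eqref{tight}, and let $\delta\le\eta^2\min_ir_i^d$. The number of choices of $(L_i)$ is polynomial in $N$. So we may fix one choice and estimate the sum of $\exp(-\EE_k(\xi,\T_N))$ over the skeletons that satisfy \eqref{shell}.

Remove from $U$ the sites of the boxes that are adjacent to $O$. The weights $Y^k_q$ then factorize, and \eqref{Lip} and \eqref{adm} give
$$\EE_k(\xi,\T_N)\ge\sum_i\EE_k(\xi,Q_i)+\EE_k(\xi,O)-o(N^{d-1}).$$
A skeleton is determined by its restrictions to the boxes and to $O$. By Propositions~\ref{glue} and~\ref{paste} and property (a), the boxes together contribute a factor at most $\exp(-(\FF(E)-C\eta+o(1))N^{d-1})$. It remains to prove that
\begin{equation}\label{rem}
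\sum_\omega\ \max_{\xi|_O=\omega}e^{-\EE_k(\xi,O)}\le\exp\big((C\eta|\log\eta|+o(1))N^{d-1}\big),
\end{equation}
where only skeletons satisfying \eqref{shell} are considered.

The Peierls condition concerns whole configurations, so we have to close up the contours in $O$. For $p\in G_*$, let $\xi^p$ equal $\xi$ on $O\cap\{\bar\xi=p\}$ and equal $p$ elsewhere. The family $(\xi^p)$ and the restriction $\xi|_O$ determine each other.

Call a site $y$ \emph{exceptional} if $y^+$ meets $O$ and one of the following holds:
\begin{itemize}
\item $\bar\xi$ is not constant on $y^+$;
\item $y^+$ meets a box, and $\xi\ne\bar\xi$ somewhere on $y^+$.
\end{itemize}
By \eqref{left} and \eqref{shell}, there are at most $C\eta N^{d-1}$ exceptional sites.

For any other site $y$ there are two possibilities. In the first, $y^+\subset O\cap\{\bar\xi=p\}$ for some $p$. Then $\xi^p=\xi$ on $y^+$, and $y$ is correct for the other members of the family. In the second, $y$ is correct for every $\xi^p$, and it is also correct for $\xi$ if $y^+$ meets $O$. Combining this with \eqref{coer} and \eqref{adm}, we get
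$$\EE_k(\xi,O)\ge\sum_{p\in G_*}\sum_{y\in\T_N}g_y(\xi^p)-C\eta N^{d-1}-o(N^{d-1}).$$

The same alternative shows that a contour of $\xi^p$ at distance more than $1$ from the exceptional sites is a contour of $\xi$, and hence is large. So $\xi^p$ has at most $C\eta N^{d-1}$ small contours. Each of them meets the set $\mathcal Y$ of sites within distance $3$ of $B(\bar\xi)\cup\bigcup_i\partial Q_i$. This set does not depend on $\xi$, and $|\mathcal Y|\le CN^{d-1}$ by (a). Applying \eqref{count} to each $\xi^p$ gives \eqref{rem}. We conclude by letting $\eta\to0$.
\end{proof}

\subsection{Bounding the free energy from above}

\begin{prop}\label{up}
For every partition $E$ and every $\delta>0$,
$$\liminf_{N\to\infty}N^{1-d}\log\mu_N\big(\|\chi^N-\chi_E\|_{L^1}<\delta\big)\ge-\FF(E).$$
\end{prop}

\begin{proof}
Choose the $L_i$ so that the second line of \eqref{shell} holds. Take the configuration equal to $\zeta^i$ in each $Q_i$ and to $\bar\xi$ in $O$, and let $\xi^*$ be its skeleton. All the spins of $\xi^*$ are stable labels. The flat pieces belong to large contours, so $\xi^*=\zeta^i$ at all the sites of $Q_i$ at distance more than $2k$ from $\partial Q_i$.

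Let $Q_i'$ be the box concentric with $Q_i$ of parameter $M_i=\lfloor(1-\eta)L_i\rfloor$. By \eqref{left} and \eqref{shell}, at most $C\eta N^{d-1}$ sites of $B(\xi^*)$ lie outside the boxes $Q_i'$.

In each $Q_i'$, replace $\xi^*$ by one of the interfaces $\xi^i$ given by Proposition~\ref{paste}. The resulting configuration $\xi$ has only large contours, so it is a skeleton. The components of its metastable region have diameter bounded independently of $N$. On them $Y^k_q=Y_q^\infty$ for large $N$. By \eqref{loc},
$$\EE_k(\xi,\T_N)\le\sum_i\EE_\infty\big(\xi^i,(Q_i')^+\big)+C\eta N^{d-1}+o(1).$$
We sum over the choices of the $\xi^i$ and use Propositions~\ref{comp} and~\ref{paste} and property (a). These skeletons have total probability at least $\exp(-(\FF(E)+C\eta)N^{d-1})$.

Finally, the boxes have total volume at most $C\eta N^d$. By \eqref{vol}, the erasing changed at most $CkN^{d-1}$ spins. Hence $\|\chi^N-\chi_E\|_{L^1}\le C\eta+o(1)$ for all these skeletons. Letting $\eta\to0$ finishes the proof.
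\end{proof}

\subsection{Proof of Theorems~\ref{T1} and~\ref{T2}}

\begin{proof}[Proof of Theorem~\ref{T1}]
By Proposition~\ref{comp}, the laws of $\chi^N$ are exponentially tight in $L^1$ at speed $N^{d-1}$, and every point that is not of the form $\chi_E$ has infinite local rate. By Propositions~\ref{low} and~\ref{up}, the local rate at $\chi_E$ is $\FF(E)$.

Hence $\chi^N$ satisfies a large deviation principle with this rate function, which is lower semicontinuous and has compact sublevel sets \cite[Theorem~4.1.11 and Lemma~1.2.18]{DZ}. The last two claims of Proposition~\ref{comp} also give $\FF(E)\ge c\,\HH^{d-1}(J_E)$.

The map $\chi\mapsto\sum_q\rho_q\chi_q$ is continuous and injective. By Lemma~\ref{LLN}, the image of $\chi^N$ is exponentially equivalent to $u_N$. So (i), (ii) and the lower semicontinuity of $\II$ follow from \cite[Theorems~4.2.1 and~4.2.13]{DZ}.

To prove convexity, take a small polyhedron of phase $q$ inside phase $p$. Thin slabs give
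\begin{equation}\label{width}
\tau_{pq}(\nu)+\tau_{pq}(-\nu)\ge c|\nu| .
\end{equation}
Now let $\nu_1,\nu_2$ be linearly independent. Replace a face with normal parallel to $\nu_1+\nu_2$ by finer and finer zigzags with normals parallel to $\nu_1$ and $\nu_2$. The additional lateral area tends to zero, and $\tau_{pq}$ is bounded on the sphere. Lower semicontinuity therefore gives $\tau_{pq}(\nu_1+\nu_2)\le\tau_{pq}(\nu_1)+\tau_{pq}(\nu_2)$. For dependent vectors the same inequality follows from \eqref{width} and homogeneity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Since the $\rho_q$ are linearly independent, the mean of a profile with $\II<\infty$ determines the volumes of the phases. The sublevel sets of $\II$ are compact. Hence $m$ is attained, and the infimum of $\II$ over the set defining $\mathcal A_\delta$ tends to $m$ as $\delta\to0$.

For the same reason, if $\mathcal O\supset\mathcal M$ is open and $\delta$ is small, the infimum over the part of that set outside $\mathcal O$ is larger than $m$. The interior of the set contains $\mathcal M$. So (i) follows from Theorem~\ref{T1}.

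Part (ii) is a standard small-volume argument, which we include. By convexity and \eqref{width}, $W$ is a convex body with support function $\tau_{pq}$. Subtracting a linear function from $\tau_{pq}$ translates $W$ and does not change $\FF$, so we may assume that $\tau_{pq}>0$ on the sphere. We regard $\FF$ as a function of the set $E=E_q$, and we write $v=v_q$.

In $\R^d$, Wulff's theorem states that $\FF(E)\ge w|E|^{1-1/d}$ for a constant $w>0$, with equality exactly for the translates and dilates of $W$ \cite{FM}. A set $E\subset\T$ can be cut open along $d$ coordinate hyperplanes whose sections have area at most $|E|$. This increases $\FF$ by at most $C|E|$. Thus sets of small volume in $\T$ satisfy $\FF(E)\ge(w/2)|E|^{1-1/d}$.

Let $E$ be a minimizer, so that $\FF(E)\le wv^{1-1/d}$. Apply the stability of Wulff's inequality \cite{FMP} to the set cut open. It shows that, as $v\to0$, all but $o(v)$ of the volume of $E$ lies in a ball $D_{t_0}$ of radius $t_0=Cv^{1/d}$. Put $\lambda(t)=|E\setminus D_t|$ for the concentric balls $D_t$. For almost every $t\in(t_0,1/4)$, splitting $E$ along $\partial D_t$ gives
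$$wv^{1-1/d}\ge w(v-\lambda)^{1-1/d}+\frac w2\lambda^{1-1/d}-C|\lambda'|.$$
Since $\lambda=o(v)$, we get $-\lambda'\ge c\lambda^{1-1/d}$. For small $v$ this forces $\lambda(1/4)=0$. So $E$ can be viewed as a subset of $\R^d$, and Wulff's theorem applies.
\end{proof}

\section{The Potts model at its transition point}\label{S5}

Consider the nearest-neighbor Potts model with $n$ colors at inverse temperature $\beta$. Put $\lambda=e^\beta-1$ and $\varepsilon=1/n$. We write its Edwards--Sokal representation as a spin system in which every configuration has positive weight.

The spin at $x$ consists of a mark $c_x\in\{0,1,\dots,n\}$ and a bit for each of the $d$ edges leaving $x$ in a positive direction. An edge is \emph{open} if its bit is $1$ and its endpoints have the same nonzero mark. The weight of a configuration is the product of the following factors.
\begin{itemize}
\item An edge whose endpoints have the same nonzero mark has weight $\lambda$ if its bit is $1$, and weight $1$ otherwise. Any other edge has weight $\varepsilon$ if its bit is $1$, and weight $1-\varepsilon$ otherwise.
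\item A site with mark $0$ has weight $n(1-\varepsilon)$. A site with a nonzero mark has weight $\varepsilon$ if it has no open edge, and weight $1$ otherwise.
\end{itemize}
Fix the open edges and the marks of the clusters with at least two sites, and sum over the remaining variables. Each edge that is not open gives $1$, and each isolated site gives $n$. So the open edges have the random cluster distribution, and giving independent uniform colors to the sites with mark $0$ produces the Potts model.

Let $\Phi_x$ be minus the logarithm of the product of the weights of $x$ and of its $d$ edges. Let $G$ consist of the $n$ ordered spins $(c,1,\dots,1)$, $c\ne0$, and the disordered spin $(0,0,\dots,0)$.

\begin{prop}
If $|d\log\lambda-\log n|\le1$, the Peierls condition holds with $\kappa=c\log n-C$, where $c$ and $C$ depend only on $d$.
\end{prop}

\begin{proof}
At the price of a factor $e^{C|B|}$, we may take $\lambda^d=n$ and replace the factors $1-\varepsilon$ by $1$. Then all the $e_q$ equal $-\log n$. We must bound $n^{-N^d}$ times the total weight of the configurations with a given set $B$.

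Given $B$, there are at most $2e^{C|B|}$ ways to choose the bits, the open edges and the set of sites with mark $0$. Fix one of them. Let $n_1$ be the number of factors $\varepsilon$. For an open cluster $\mathcal C$, let $b(\mathcal C)$ be the number of pairs formed by a site of $\mathcal C$ and an incident edge that is not open. The number of open edges is $dN^d-\sum b(\mathcal C)/2$. Summing over the marks gives at most
$$n^{N^d}\,n^{-n_1}\prod_{\mathcal C}n^{1-b(\mathcal C)/(2d)} .$$

Isolated sites contribute $1$ to the product. For large $N$, all the other clusters, except at most one that covers more than half of the torus, have $b(\mathcal C)\ge4d-2>2d$. So the product is at most $n^{1-cn_2}$, where $n_2$ is the sum of $b(\mathcal C)$ over the clusters with at least two sites.

Suppose that nothing counted by $n_1$ or $n_2$ occurs within distance $3$ of $x$. Then the sites of $x^+$ either all have every edge open, or all carry the disordered spin. In both cases $x$ is correct. Hence $n_1+n_2\ge c|B|$, which proves the claim.
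\end{proof}

For large $n$ the transition point lies in this range of $\beta$. At that point the measure on the torus converges to a mixture in which the $n$ ordered phases and the disordered phase all have positive weight \cite{KS,BKM}. By Theorem~\ref{T1}, all $n+1$ ground states must then be stable. Thus Theorems~\ref{T1} and~\ref{T2} describe the coexistence of these $n+1$ phases in every dimension $d\ge2$. In particular, a small ordered droplet in the disordered phase has the Wulff shape, and so does a small disordered droplet in an ordered phase.

\end{document}
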